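\documentclass[leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\vt}{\vartheta}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

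\begin{document}
\title{\bf\normalsize THE INVISCID LIMIT OF RAPIDLY ROTATING FLUIDS\\
BETWEEN NO-SLIP WALLS FAILS FOR LARGE DATA}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the vanishing viscosity limit, in the \emph{energy norm}, for the
three-dimensional Navier--Stokes equations of a rapidly rotating fluid between two
flat no-slip walls. The expected limit solves the two-dimensional Euler equations
with Ekman friction, and convergence is known when it is small. We show that the
result is false for every smooth flow whose speed somewhere exceeds an absolute
constant. Perturbations of the force which tend to zero in $L^1_tL^2_x$ produce
smooth solutions converging to a continuum of other limits. If the flux across the
stream is required to vanish, as in a channel, the failure occurs with no force at
all. The proof is reduced to the existence of travelling rolls in the Ekman layer
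which exert more drag than the Ekman spiral. These are constructed without spectral
assumptions or numerical computation.

\vspace{.2cm}
{\bf Mathematics Subject Classification} 35Q30, 76D10, 76E30, 76U05.

\vspace{.2cm}
{\bf Keywords.} Navier--Stokes equations, inviscid limit, no-slip condition, Ekman
layer.
\end{abstract}

\section{Introduction and some results.}
We study the convergence in the energy norm, as $\nu\to0$, of the solutions of
\begin{equation}\label{ns}
\left\{\begin{array}{l}
\pa_tu^\nu+(u^\nu\cdot\nabla)u^\nu+\frac2\nu\,e_3\times u^\nu+\nabla p
=\nu\Delta u^\nu+f^\nu,\\
\dv u^\nu=0,\\
u^\nu(0)=u_0^\nu,
\end{array}\right.
\end{equation}
in $\Om=\T^2\times(0,1)$, $\T=\R/2\pi\mathbb Z$, under the no-slip condition
\begin{equation}\label{bc}
u^\nu=0\quad\text{for }x_3=0\text{ and }x_3=1 .
\end{equation}
The expected limit is the horizontal field $\bar u(t,x_h)$, $x_h\in\T^2$, which
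solves the Euler equations with Ekman friction,
\begin{equation}\label{eu}
\pa_t\bar u+(\bar u\cdot\nabla)\bar u+2\bar u+\nabla\bar p=f,\qquad\dv\bar u=0 .
\end{equation}
Except in Theorem \ref{unforced}, pressures are periodic, and $\bar u$ and $f$ are
smooth on $[0,T]\times\T^2$, divergence free, and of mean zero. We identify
horizontal vectors with complex numbers, so that $e_3\times U=iU$.

\begin{definition}
A family of data $(u_0^\nu,f^\nu)$ is \emph{admissible} for $\bar u$ if
$u^\nu_0\to\bar u(0)$ in $L^2(\Om)$ and $f^\nu\to f$ in $L^1(0,T;L^2(\Om))$. The
\emph{inviscid limit holds at $\bar u$} if, for every admissible family, the
Leray--Hopf solutions of \eqref{ns}, \eqref{bc} converge to $\bar u$ in
$L^\infty(0,T;L^2(\Om))$.
\end{definition}

This is the formulation used, without rotation, by Kato \cite{K} and by Vasseur and
Yang \cite{VY}.

How much of the inviscid limit survives at a wall depends on the boundary condition.
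Without rotation, and under the slip condition $u\cdot n=0$, $\curl u\times n=0$,
Beir\~ao da Veiga and Crispo \cite{BC} showed that convergence in norms which control
the trace of the vorticity fails on curved boundaries. Under such conditions the Euler
solution is nevertheless the limit in weaker norms, see \cite{IS}, \cite{MR}. Under
the no-slip condition the question is whether the Euler solution is the limit at all.
By Kato's theorem, this is decided in a layer of thickness $\nu$.

Problem \eqref{ns} is the classical case in which the laminar boundary layer has
exactly this thickness. In the variables $(t',X,z)=(t,x_h,x_3)/\nu$, the layer below a
stream of velocity $U$ is governed by
\begin{equation}\label{layer}
\left\{\begin{array}{l}
\pa_{t'}\cU+(\cU\cdot\nabla)\cU+2e_3\times(\cU-U)+\nabla\mathcal P=\Delta\cU,
\quad\dv\cU=0,\\
\cU=0\ \text{ for }z=0,\qquad \cU\to U\ \text{ as }z\to\infty .
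\end{array}\right.
\end{equation}
One solution is the Ekman spiral $E_U=(1-e^{-(1+i)z})U$. Its wall stress is $(1+i)U$.
Since $i\bar u$ is a gradient, the two walls produce the term $2\bar u$ in
\eqref{eu}.

Grenier and Masmoudi \cite{GM} justified this friction law for a fixed horizontal
viscosity. For \eqref{ns}, the energy method of Masmoudi \cite{M} and of Desjardins,
Dormy and Grenier \cite{DDG} shows that the inviscid limit holds at $\bar u$ if
$\max|\bar u|$ is below an absolute constant. Rousset \cite{R} replaced smallness by
spectral stability of the spiral, for prepared data. See also \cite{CDGG}. Experiments
and computations show that the spiral is unstable for large $|U|$, see \cite{F},
\cite{L}, and Desjardins and Grenier \cite{DG} proved that spectral instability
implies nonlinear instability of the layer. That instability is confined to a set of
volume $O(\nu)$, so it does not contradict convergence in $L^2$. To our knowledge it
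has remained open whether the inviscid limit holds for large $\bar u$. We show that it
never does.

\begin{theorem}\label{main}
There is an absolute constant $R_0$ such that the inviscid limit fails at every smooth
solution $\bar u$ of \eqref{eu} with $\max|\bar u|>R_0$.

More precisely, let $u_0^\nu$ be any smooth divergence free fields which satisfy
\eqref{bc} and converge to $\bar u(0)$ in $L^2$. There are smooth forces $f^\nu\to f$
in $L^1(0,T;L^2)$ such that \eqref{ns}, \eqref{bc} has smooth solutions on $[0,T]$,
and these converge in $C([0,T];L^2)$ to a field $\tilde u$ with
$\tilde u(T)\ne\bar u(T)$. A continuum of different limits $\tilde u$ is obtained in
this way.
\end{theorem}

In a periodic direction one may prescribe the flux instead of the mean pressure
gradient. We speak of the \emph{channel normalization} when
\begin{equation}\label{chan}
\int_\Om u^\nu_2\,dx=0,\qquad p=\pi(t)\,x_2+\text{a periodic function}.
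\end{equation}
A uniform stream along $x_1$ is then allowed, and \eqref{eu} predicts that it decays
like $e^{-2t}$. Here no force is needed.

\begin{theorem}\label{unforced}
Let $U_0\ge R_0$. There are $t_1>0$ and smooth, uniformly bounded data with
$\|u_0^\nu-U_0e_1\|_{L^2}\le C\sqrt\nu$ such that the following holds. All Leray--Hopf
solutions of \eqref{ns}, \eqref{bc}, \eqref{chan} with $f^\nu=0$ converge in
$L^\infty(0,t_1;L^2)$ to a uniform stream $s(t)e_1$, and
\[
s(t)<U_0e^{-2t}\qquad\text{for }0<t\le t_1 .
\]
\end{theorem}

Both theorems follow from the existence of travelling waves of \eqref{layer} with more
drag than the spiral. For $k\in\R^2\setminus\{0\}$ put $\hat k=k/|k|$, and consider
the divergence free fields
\begin{equation}\label{ansatz}
\cU=\big(E_U+m+\psi_z\,\hat k+w\,i\hat k,\ -|k|\psi_\vt\big),\qquad
\vt=k\cdot X-\omega t'.
\end{equation}
Here $m(z)$ is horizontal, the real functions $\psi(\vt,z)$ and $w(\vt,z)$ are
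$2\pi$-periodic in $\vt$ with mean zero, and $\psi,\psi_z,w,m$ vanish at $z=0$.

\begin{theorem}\label{rolls}
Let $|U_*|\ge R_0$. There are $k_*\ne0$, $a_0>0$, a neighborhood $\cN$ of
$(U_*,k_*)$, and smooth real functions $\omega$, $r$ on $\cN$, with $|r|<a_0^2$, such
that:

a) For $(U,k)\in\cN$ and $|a|\le a_0$ there is a field \eqref{ansatz}, with
$\omega=\omega(U,k)$, which solves \eqref{layer} with an additional force
$a\,(a^2-r(U,k))\,\mathcal E$. The functions $\psi,w,m,\mathcal P,\mathcal E$ are
smooth in $(\vt,z,U,k,a)$, and decay exponentially in $z$ with all their derivatives.
The first four vanish for $a=0$.

b) The function $r(U_*,\cdot)$ takes both signs in every neighborhood of $k_*$.

c) $-2i\int_0^\infty m\,dz=a^2\,\Gamma(U,k,a^2)$, where $\Gamma$ is smooth and
$\Gamma\cdot U_*>0$.
\end{theorem}

Where $r>0$, the choice $a=\sqrt r$ gives an exact solution of \eqref{layer}. Its mean
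wall stress is $(1+i)U+r\,\Gamma$.

\section{Remarks}
A Coriolis term $\varepsilon^{-1}e_3\times u$ with viscosity $\beta\varepsilon$, for
fixed $\beta>0$, reduces to \eqref{ns} by a change of the units of time and velocity.
The friction coefficient is then $\sqrt{2\beta}$, and the hypothesis of Theorem
\ref{main} reads $\max|\bar u|>R_0\sqrt{\beta/2}$.

\vspace{.2cm}
The failure is caused by the wall. Under the slip condition of \cite{BC}, any
two-dimensional solution of the undamped Euler equations satisfies the boundary
condition on flat walls. The energy inequality then gives convergence for all
admissible families, whatever the amplitude. Under \eqref{bc}, the same argument
applies to the approximate solution of Proposition \ref{trans} with $D=\emptyset$. By
Hardy's inequality, the only singular term in the estimate for the difference $d$ is at
most $C\nu\max|\bar u|\,\|\pa_3d\|^2_{L^2}$. The dissipation absorbs it for small
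$\bar u$. This is the result of \cite{M}, \cite{DDG}, and it also applies under
\eqref{chan}.

\vspace{.2cm}
We do not settle the no-slip problem without rotation. Nor do we know whether Theorem
\ref{main} holds with $f^\nu=f$ and a periodic pressure. No attempt is made to compute
$R_0$.

\vspace{.2cm}
The inflectional instability of skewed layers goes back to Gregory, Stuart and Walker
\cite{GSW}. Ekman rolls of finite amplitude have been studied with the help of
numerical computation, see \cite{B}, \cite{INT}. The resolvent bounds of Lemma
\ref{res}, and the splitting of a no-slip solution into a slip solution and a wall
layer, follow the pattern of \cite{CLWZ}. Slowly modulated wave trains are classical
\cite{HK}, and the iteration in Section 6 is Neishtadt's \cite{N}. Two points are
specific to the present proof. The cubic coefficient of the bifurcation is dominated by
an explicit logarithmic term, see \eqref{l3}. Also, the whole layer has $L^2$ norm
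$O(\sqrt\nu)$, so the phase of the rolls can be reset many times by a vanishing force.

\section{A main estimate}
Fix $U_*$ and put $\mu=e^b/|U_*|$, with $b$ as in Lemma \ref{profile}. Throughout,
$\mu$ is small. We take the first horizontal axis along $k$. In this section and the
next, $k$ also denotes the length of this vector, and $\pa_x=k\pa_\vt$. Write
\[
\mu E_U=V_b+V+iW,\qquad V_b=e^b\cos b-1,\qquad\omega=k(V_b+\si)/\mu,
\]
and replace $\psi,w,m=m_1+im_2$ in \eqref{ansatz} by $\mu^{-1}$ times these functions.
With $\zeta=\Delta\psi$, system \eqref{layer} becomes
\begin{equation}\label{sys}
\left\{\begin{array}{l}
(V+m_1-\si)\zeta_x-(V+m_1)''\psi_x+[\psi,\zeta]=\mu(\Delta\zeta+2w_z),\\[2pt]
(V+m_1-\si)w_x-(W+m_2)'\psi_x+[\psi,w]=\mu(\Delta w-2\psi_z),\\[2pt]
\mu(m''-2im)=-\langle\psi_x(\psi_z+iw)\rangle' .
\end{array}\right.
\end{equation}
Here $\langle\cdot\rangle$ is the mean in $\vt$, and $[\psi,g]$ is
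$\psi_zg_x-\psi_xg_z$ minus its mean. The pressure is recovered from the momentum
equations.

The direction of $k_*$ is chosen so that, in these axes, $\mu U_*=e^{(1+i)b}$. For this
direction and $U=U_*$ we have $V=v$, where, with $s=z-b$,
\[
v=1-e^{-s}\cos s,\qquad W=e^b\sin b+e^{-s}\sin s .
\]
Thus $v(b)=v''(b)=0$ and $v'(b)=W'(b)=1$. We set
\[
K=-\frac{v''}v=\frac{2\sin s}{e^s-\cos s},\qquad K(b)=2 .
\]

\begin{lemma}\label{profile}
There is $b\in(1,\pi/2)$ such that $z=b$ is the only zero of $v$ in $[0,\infty)$, and
the Dirichlet operator $-\pa_z^2-K$ on $(0,\infty)$ has a negative eigenvalue.
\end{lemma}

\begin{proof}
Let $b_*\in(1,\pi/2)$ be the first positive root of $e^{b_*}\cos b_*=1$. In the
variable $s$, the function $v$ is negative on $(-b_*,0)$ and positive on $(0,\infty)$.
Let $\varphi=v$ on $(-b_*,0)$ and $\varphi=0$ elsewhere. The form
$\int(\varphi')^2-K\varphi^2$ vanishes at $\varphi$. Its derivative in the direction of
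a test function $\eta$ is $2\eta(0)$, so it is negative at some $\varphi-t\eta$. It
stays negative after a cut-off near $s=-b_*$, where $\varphi$ vanishes linearly and $K$
has a simple pole. Take $b<b_*$ close to $b_*$. The essential spectrum is $[0,\infty)$,
since $K$ decays.
\end{proof}

Let $-k_0^2$ be the lowest eigenvalue. It is simple. Its eigenfunction $\phi$,
normalized in $L^2$, is positive for $z>0$ and decays exponentially.

For a harmonic of wavenumber $\ka\ge k_0/2$, put
\[
\de=(\mu/\ka)^{1/3},\qquad\Delta=\pa_z^2-\ka^2,\qquad\cA=v-\si+i\de^3\Delta,\qquad
\rho=|v-\re\si|+\de .
\]
We write $\|\cdot\|$ for the norm of $L^2(0,\infty)$, and
\[
\|g\|_+^2=\|g'\|^2+\ka^2\|g\|^2,\qquad
\|g\|_-=\sup\Big\{\Big|\int g\varphi\Big|:\|\varphi\|_+\le1\Big\}.
\]
The positive constants $C,c,\si_0$ do not depend on $\mu,\ka,\si$.

\begin{lemma}\label{res}
If $|\si|\le\si_0$ and $|\im\si|\le\si_0\de$, then $\cA:H^2\cap H^1_0\to L^2$ has an
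inverse $\cR$. Moreover $\int g\,\cR f=\int f\,\cR g$, and
\begin{gather}
\|\rho\,\cR f\|+\de^2\|\cR f\|_++(\de\ka)^{1/2}\|\cR f\|_-\le C\|f\|,\label{r1}\\
\|\cR f\|\le C\|f/\rho\|,\qquad\de^{3/2}\|\cR f\|_+\le C\|\rho^{-1/2}f\|.\label{r2}
\end{gather}
\end{lemma}

\begin{proof}
The term $\im\si$ is a small perturbation in each estimate, so let $\si$ be real. Put
$y=v-\si$, and let $\cA g=f$. Multiplication by $\bar g$ gives
\begin{equation}\label{diss}
\de^3\|g\|_+^2=\im\int\bar fg .
\end{equation}
Multiply by $\chi\bar g$, where $\chi=y(y^2+\de^2)^{-1/2}$, and take the real part.
This gives $\int y\chi|g|^2\le\int|fg|+C\de^2\|g'\|\|g\|$. The set $\{|y|\le2\de\}$ is
an interval of length comparable to $\de$. Poincar\'e's inequality there shows that
$\int\rho|g|^2\le C\int y\chi|g|^2+C\de^3\|g'\|^2$. Hence
\[
\|\rho^{1/2}g\|^2+\de^3\|g\|_+^2\le C\int|fg| .
\]
This gives the second bound in \eqref{r2}, and $\de\|g\|+\de^2\|g\|_+\le C\|f\|$. Since
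$\cA$ equals its transpose, it is invertible. Multiplication by $y\bar g$ gives
$\|yg\|^2\le\|f\|\|yg\|+C\de^3\|g'\|\|g\|$, so $\|\rho g\|\le C\|f\|$. The first bound
in \eqref{r2} is dual to this one. Finally,
$\|\varphi/\rho\|\le C(\de^{-1/2}\|\varphi\|_{L^\infty}+\|\varphi\|)
\le C(\de\ka)^{-1/2}\|\varphi\|_+$.
\end{proof}

\begin{lemma}\label{reg}
Let $\ka\le2k_0$ and $|\si|\le\si_0\de$. Let $f\in H^2\cap H^1_0$ satisfy
$\|f\|_++\de^{3/2}\|f''\|\le C_0$. Then, with constants depending on $C_0$,
\begin{gather}
\cR f=\frac f{v-i\de}+e,\qquad\|\rho e\|\le C\de^{1/2},\label{g1}\\
\|\cR f\|_-+\de^{1/2}\|\cR f\|+\de^{3/2}\|\cR f\|_+
+\de^{3/2}\Big|\int(\cR f)'\,\cR\phi\Big|\le C.\label{g2}
\end{gather}
If $\si$ is real and $|f(b)|\ge1/C_0$, then $\im\int\bar f\,\cR f\ge c$.
\end{lemma}

\begin{proof}
Let $P=(v-i\de)^{-1}$. The function $\cA(fP)-f=(i\de-\si)fP+i\de^3\Delta(fP)$ has norm
$O(\de^{1/2})$. By \eqref{r1}, this proves \eqref{g1} and $\|e\|_+\le C\de^{-3/2}$.
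Since $P-v'P$ is bounded,
\begin{equation}\label{logs}
\int_0^{2b}P=O(1),\qquad\int_b^{2b}P=\log(1/\de)+O(1).
\end{equation}
If $\|\varphi\|_+\le1$, then $f\varphi$ is bounded in $L^1\cap C^{1/2}$. So
$\|fP\|_-\le C$, and the first three terms of \eqref{g2} are bounded.

For the fourth, write $f=\frac{f(b)}{\phi(b)}\phi+f_0$. We have
$\int(\cR\phi)'\cR\phi=0$. Hardy's inequality and \eqref{r2} give $\|\cR f_0\|\le C$,
and it remains to integrate by parts.

Finally let $g=\cR f$ and $y=v-\si$. Test $\cA g=f$ with $\eta=y'\eta_0(y/\de)$, where
$\eta_0$ is an even bump of integral one. Since
$y\eta=\de^2\pa_z[\eta_1(y/\de)]$ with $\eta_1$ compactly supported, we obtain
$\de|f(b)|\le C\de^{5/2}\|g\|_++C\de^{3/2}$. Now use \eqref{diss}.
\end{proof}

Next we introduce the wall layer. Define $\ell$ by
$\ell^2=\ka^2+i(v(0)-\si)\de^{-3}$ and $\re\ell>0$. Both $\re\ell$ and $|\ell|$ are
comparable to $\ka+\de^{-3/2}$. Set
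\[
h=\Big(1+\frac{v'(0)}{4i\de^3\ell}\Big(z^2+\frac z\ell\Big)\Big)e^{-\ell z}.
\]
The identity
$\cA(pe^{-\ell z})=\big((v-v(0))p+i\de^3(p''-2\ell p')\big)e^{-\ell z}$ shows that
\begin{equation}\label{h}
|h|+\frac{|h'|}{|\ell|}+|\ell|^2|\cA h|\le Ce^{-c|\ell|z},\qquad
\Big|\int he^{-\ka z}\Big|\ge\frac c{|\ell|}.
\end{equation}

We now linearize the first two equations of \eqref{sys}, divide by $i\ka$, and add a
multiplier $\la$:
\begin{equation}\label{lin}
\left\{\begin{array}{l}
\cA(\zeta-\la\phi)-v''\psi+2i\de^3w'=F,\qquad\zeta=\Delta\psi,\\[2pt]
\cA w-W'\psi-2i\de^3\psi'=G,\\[2pt]
\psi(0)=\psi'(0)=w(0)=0 .
\end{array}\right.
\end{equation}
Let $|k-k_0|\le\mu^{1/3}$. We consider two cases.
\begin{itemize}
\item[(I)] $\ka=k$ and $|\si|\le\si_0\de$. The number $\la\in\C$ is unknown, and
$\int\psi\phi=a$ is prescribed.
\item[(II)] $\ka=nk$ with $n\ge2$, $\si$ is real, $|\si|\le\mu^{1/3}$, and $\la=a=0$.
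\end{itemize}
Put $\cF=F-2i\de^3(\cR G)'$. By \eqref{r1}, $\|\cF-F\|\le C\de\|G\|$.

\begin{theorem}\label{est}
In both cases, for $F,G\in L^2$, problem \eqref{lin} has a unique solution with
$(\psi,w)\in H^4\times H^2$. It satisfies
\begin{equation}\label{dec}
\zeta=-K\psi+\la\phi+\cR(\cF+\Phi)+\al h,\qquad\al=\zeta(0),
\end{equation}
where
\begin{equation}\label{Phi}
\Phi=-\si K\psi-2i\de^3\big(\cR(W'\psi+2i\de^3\psi')\big)'+i\de^3\Delta(K\psi)
-\al\cA h .
\end{equation}
With $B=|a|+\de^{-1/2}\|\cF\|$,
\begin{equation}\label{mainest}
\|\psi\|_++|\la|+\frac{\|\zeta\|}{(|\ell|\ka)^{1/2}}+\frac{|\al|}{|\ell|\ka^{1/2}}
+\frac{\|\Phi\|}{\de\ka^{1/2}}\le CB .
\end{equation}
In case {\rm(I)}, $\|\psi-a\phi\|_+\le C(\de^{1/2}|a|+\de^{-1/2}\|\cF\|)$, and
\begin{equation}\label{lam}
\la=(k_0^2-k^2)a-\int(\cF+\Phi)\,\cR\phi+O(\de^{3/2}B).
\end{equation}
\end{theorem}

\begin{proof}
Consider a solution. The function $q=\zeta+K\psi-\la\phi-\al h$ vanishes at $z=0$.
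Since $vK=-v''$, it satisfies $\cA q=\cF+\Phi$. This is \eqref{dec}. Let
\[
Y=\|\psi\|_++|\la|+(\de\ka)^{-1/2}(\|\cF\|+\|\Phi\|).
\]
By \eqref{r1}, $\|q\|_-\le C(\de\ka)^{-1/2}\|\cF+\Phi\|$ and
$\|q\|\le C(\ka/\de)^{1/2}Y$.

The conditions on $\psi$ at the wall give $\int\zeta e^{-\ka z}=0$. Hence, by
\eqref{h},
\begin{equation}\label{alpha}
|\al|\le C|\ell|\big(\ka^{1/2}\|q\|_-+\|\psi\|_++|\la|\big)\le C|\ell|\ka^{1/2}Y,
\end{equation}
and so $\|\zeta\|\le C(|\ell|\ka)^{1/2}Y$. Since $|\si|\le C\de\ka$ and
$\de^4|\ell|\le C$, it follows from \eqref{Phi} that
\begin{equation}\label{Phiest}
\|\Phi\|\le C\big(\de\|\psi\|_++\de^3\|\zeta\|+|\al||\ell|^{-5/2}\big)
\le C\de\ka^{1/2}Y .
\end{equation}

Now read \eqref{dec} as $(\Delta+K)\psi=\la\phi+q+\al h$. The form of $-\Delta-K$ is
uniformly coercive for $\|\cdot\|_+$, on $H^1_0$ in case (II), and on the orthogonal
complement of $\phi$ in case (I). Moreover
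$|\int h\varphi|\le C|\ell|^{-3/2}\|\varphi\|_+$ for $\varphi\in H^1_0$. Therefore
\begin{equation}\label{perp}
\|\psi-a\phi\|_+\le C\big(\|q\|_-+|\al||\ell|^{-3/2}\big)
\le C\de^{-1/2}\|\cF\|+C\de^{1/2}Y,
\end{equation}
where we used the first inequality in \eqref{alpha}, and \eqref{Phiest}. In case (I),
testing with $\phi$ gives $\la=(k_0^2-k^2)a-\int q\phi-\al\int h\phi$, with
$\int h\phi=O(|\ell|^{-2})$. Altogether $Y\le CB+C\de^{1/2}Y$. So $Y\le CB$, and all
the estimates follow.

With $v$ replaced by $1$, and $v''$, $W'$, $\la$ by $0$, problem \eqref{lin} is solved
by the Lax--Milgram lemma. The omitted terms are compact. Hence the problem is
Fredholm of index zero, and uniqueness gives existence.
\end{proof}

\section{Proof of Theorem \ref{rolls}}
In this section $\de=(\mu/k)^{1/3}$, so $\de^3$ is comparable to $\mu$.

\vspace{.2cm}
\emph{Step 1. A neutral mode.} Let $(\psi_1,w_1,\la_1)$ solve case (I) with $a=1$ and
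$F=G=0$. It depends analytically on $k$ and holomorphically on $\si$. Theorem \ref{est}
gives
\[
\|\psi_1-\phi\|_+\le C\de^{1/2},\qquad\|\psi_1''\|\le C\de^{-3/4},\qquad
|\al_1|\le C\de^{-3/2}.
\]
So Lemma \ref{reg} applies to $f_1=W'\psi_1$, and
\begin{equation}\label{w1}
\begin{aligned}
w_1&=\cR f_1+2i\de^3\cR\psi_1',\\
\Phi_1&=-\si K\psi_1-2i\de^3(\cR f_1)'+O_{L^2}(\de^{9/4}).
\end{aligned}
\end{equation}
By \eqref{lam} and \eqref{g2},
\[
\la_1=k_0^2-k^2+\si M(k,\si)+O(\de^{3/2}),\qquad M=\int K\phi\,\cR\phi,\qquad|M|\le C .
\]
Since $K(b)=2$, \eqref{g1} gives $\im\int(K-2)\phi\,\cR\phi=O(\de^{1/2})$. The last
assertion of Lemma \ref{reg} then shows that $\im M(k,0)\ge c$.

By Cauchy's estimate, $M(k,\si)=M(k,0)+O(|\si|/\de)$. So for $|\si|\le\mu^{5/12}$,
\begin{equation}\label{disp}
\la_1=k_0^2-k^2+\si M(k,0)+O(\mu^{1/2}),\qquad
\pa_\si\la_1=M(k,0)+O(\mu^{1/12}).
\end{equation}
For $|k-k_0|\le\mu^{4/9}$, Rouch\'e's theorem gives a unique root in this disc,
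\[
\si^\sharp(k)=\frac{k^2-k_0^2}{M(k,0)}+O(\mu^{1/2}).
\]
It is simple, hence analytic in $k$. Its imaginary part has opposite signs at the two
ends of the interval. Let $k_*$ be a point where $\im\si^\sharp$ changes sign. Then
$\si_*=\si^\sharp(k_*)$ is real, and $|k_*-k_0|+|\si_*|\le C\de^{3/2}$.

At $(k_*,\si_*)$ we have $\la_1=0$ and $\|\Phi_1\|\le C\de^{3/2}$. Thus
\begin{equation}\label{first}
\begin{gathered}
\zeta_1=-K\psi_1+q_1+\al_1h,\qquad\|q_1\|+\de\|q_1\|_+\le C\de^{1/2},\\
\|w_1\|+\de\|w_1\|_+\le C\de^{-1/2}.
\end{gathered}
\end{equation}
As $\al_1h$ is bounded in $L^1$, we also have $|\psi_1'|\le C$ and
$|\psi_1|\le C\min(z,1)$.

\vspace{.2cm}
\emph{Step 2. Reduction to one equation.} Keep $\mu$ fixed. Add
$2\re(ik\la e^{i\vt}\cA\phi)$ to the right hand side of the first equation of
\eqref{sys}. This corresponds to a vertical force proportional to $\la$. Impose
$\int\langle\psi e^{-i\vt}\rangle\phi=a$, with $a$ real. We regard the result as an
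equation for $(\psi,w,m,\la)\in H^4\times H^2\times H^2\times\C$, with the boundary and
mean conditions of \eqref{ansatz}. Its data are in $L^2\times L^2\times L^2\times\C$,
the first two of mean zero.

The linearization at zero, for the parameters $(U_*,k_*,\si_*)$, is Fredholm of index
zero, as in the proof of Theorem \ref{est}. It is injective on the harmonic $\pm1$ by
case (I), and on the higher harmonics by case (II). It is also injective on the mean,
where it reduces to $m''-2im$. So it is invertible. By conjugation, it stays invertible
when all the spaces carry a weight $e^{\gamma z}$ with $\gamma>0$ small.

The analytic implicit function theorem gives a solution for $(U,k,\si,a)$ near
$(U_*,k_*,\si_*,0)$, where the direction of $k$ may now vary. It vanishes for $a=0$. By
elliptic regularity, it is smooth and decays exponentially with all its derivatives.
The shift $\vt\mapsto\vt+\pi$ shows that $m$ is even and $\la$ is odd in $a$. Write
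\[
\la=a\,\Lambda(U,k,\si,a^2).
\]
At $(U_*,k_*,\si_*)$ we have $\Lambda=\la_3a^2+O(a^4)$. The terms of order $a^2$ in the
solution are a mean flow $\mu^{-1}n$, with $n=n_1+in_2$, and a second harmonic
$2\re\big((\psi_2,w_2)e^{2i\vt}\big)$. We estimate them uniformly in $\mu$.

\vspace{.2cm}
\emph{Step 3. The mean flow.} By \eqref{sys}, $n(0)=0$ and
\[
n''-2in=(S_1+iS_2)',\qquad S_1=-2k\im(\bar\psi_1\psi_1'),\qquad
S_2=-2k\im(\bar\psi_1w_1).
\]
Since $\phi$ is real, $\|S_1\|\le C\de^{1/2}$. Since
$|\im(v-i\de)^{-1}|\le C\de\rho^{-2}$, \eqref{g1} and \eqref{w1} give
$\|\rho S_2\|\le C\de^{1/2}$. Put $j=-\int_0^{3b}S_2$. It follows that
$\int gS_2=-jg(b)+O(\de^{1/2})$ for every fixed smooth $g\in L^2$. Taking $g=W'$, and
using the last assertion of Lemma \ref{reg}, we find
\[
c\le j\le C .
\]
Multiplication of the equation for $n$ by $1-e^{-(1+i)z}$ gives
\begin{equation}\label{flux}
-2i\int n=-(1+i)\int(S_1+iS_2)e^{-(1+i)z}=j(i-1)e^{-(1+i)b}+O(\de^{1/2}).
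\end{equation}

Let $\chi$ be a smooth cut-off, equal to one on $[0,2b]$ and supported in $[0,3b]$. Put
$J=\chi\int_0^zS_2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{J}
\big|J+j\chi\mathbf 1_{z>b}\big|\le C(\de/\rho)^{1/2}.
\end{equation}
The function $\tilde n=n-iJ$ solves $\tilde n''-2i\tilde n=(S_1+iS_2-iJ')'-2J$, and
$S_2-J'$ is bounded in $L^2$. Hence
\begin{equation}\label{mean}
\|n_1\|_++\|n_2-J\|_+\le C,\qquad\|n_2'\|\le C\de^{-1/2},\qquad n_1''=S_1'-2n_2 .
\end{equation}
So $n_2$ has a sharp step at $z=b$, and the Coriolis force passes this step on to
$n_1''$.

\vspace{.2cm}
\emph{Step 4. The second harmonic.} It solves case (II) with $\ka=2k$ and
\[
F_2=\tfrac12(\psi_1\zeta_1'-\psi_1'\zeta_1),\qquad
G_2=\tfrac12(\psi_1w_1'-\psi_1'w_1).
\]
For $p=1,2$ write $\zeta_p=\zeta_p^0+\al_ph_p$ as in \eqref{dec}. We use
$\|fg'\|\le C\|f\|_+\|g\|_+$. By \eqref{first}, the part of $F_2$ which comes from
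$\zeta_1^0$ has norm $O(\de^{-1/2})$. Also $\|G_2\|\le C\de^{-3/2}$, so
$\|\cF_2-F_2\|\le C\de^{-1/2}$. The part which comes from $\al_1h_1$ is bounded by
$C\de^{-3/2}e^{-c|\ell|z}$. Its norm is $O(\de^{-3/4})$, even after division by $\rho$.
Thus $\|\cF_2\|\le C\de^{-3/4}$ and $\|\rho^{-1/2}\cF_2\|\le C\de^{-1}$. Theorem
\ref{est} and Lemma \ref{res} give
\begin{equation}\label{second}
\begin{gathered}
\|\psi_2\|_+\le C\de^{-5/4},\qquad|\al_2|\le C\de^{-11/4},\\
\|\zeta_2^0\|_+\le C\de^{-5/2},\qquad\|w_2\|_+\le C\de^{-7/2}.
\end{gathered}
\end{equation}

\vspace{.2cm}
\emph{Step 5. The cubic coefficient.} The number $\la_3$ is the multiplier in case (I)
with $a=0$ and
\[
F_3=\mu^{-1}(n_1''\psi_1-n_1\zeta_1)+H(\zeta),\qquad
G_3=\mu^{-1}(n_2'\psi_1-n_1w_1)+H(w).
\]
Here $H(g)$ is a linear combination, with absolute coefficients, of $\bar\psi_1g_2'$,
$\bar\psi_1'g_2$, $\psi_2\bar g_1'$ and $\psi_2'\bar g_1$.

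Call a function $g$ \emph{negligible} if $\|g\|+|\int g\,\cR\phi|\le C\de^{-3}$. By
\eqref{r1} and \eqref{g2}, each of the following conditions is sufficient:
\[
\text{(A) }\|g\|\le C\de^{-5/2},\qquad\text{(B) }\|g/\rho\|\le C\de^{-3},\qquad
\text{(C) }\|g\|_+\le C\de^{-3}.
\]
By \eqref{first}, \eqref{mean} and \eqref{second}, $\|G_3\|\le C\de^{-7/2}$. So
$\cF_3-F_3$ satisfies (A). The terms of $H(\zeta)$ which contain $\zeta_1^0$ or
$\zeta_2^0$ satisfy (A) as well. Those which contain $\al_2h_2$ are bounded by
$C\de^{-11/4}e^{-c|\ell|z}$, and satisfy (B). Those which contain $\al_1h_1$ satisfy
(B) by Hardy's inequality, because $|\al_1|\|\psi_2'\|\le C\de^{-11/4}$.

Finally, $S_1'=-2k\im\big(\bar\psi_1(q_1+\al_1h)\big)$, and
\[
n_1''\psi_1-n_1\zeta_1=-2J\psi_1+\big(Kn_1-2(n_2-J)\big)\psi_1+S_1'\psi_1
-n_1(q_1+\al_1h).
\]
After multiplication by $\mu^{-1}$, the second term on the right satisfies (C). The
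terms with $q_1$ satisfy (A). The terms with $\al_1h$ satisfy (B), since
$|n_1|+|\psi_1|\le Cz^{1/2}$.

So $\cF_3+2\mu^{-1}J\psi_1$ is negligible. In particular $B\le C\de^{-7/2}$ in Theorem
\ref{est}, and $\Phi_3$ satisfies (A). By \eqref{g1}, \eqref{logs} and \eqref{J},
\[
\int J\psi_1\,\cR\phi=-j\,\phi(b)^2\log(1/\de)+O(1).
\]
We conclude from \eqref{lam} that
\begin{equation}\label{l3}
\la_3=-\mu^{-1}\big(2j\,\phi(b)^2\log(1/\de)+O(1)\big).
\end{equation}

\vspace{.2cm}
\emph{Step 6. Conclusion.} The leading term in \eqref{l3} is real, while
$\pa_\si\la_1$ is bounded and has imaginary part at least $c$. So
$\im(\la_3/\pa_\si\la_1)>0$ for small $\mu$. Hence the complex equation
$\Lambda(U,k,\si,r)=0$ defines real analytic functions $\si(U,k)$ and $r(U,k)$ near
$(U_*,k_*)$. With this choice of $\si$, the multiplier $\la$ is $a(a^2-r)$ times a
smooth function. This proves a).

For $U=U_*$, and $k\to k_*$ along the direction of $k_*$, the same equation gives
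\[
\im\si^\sharp(k)=r(U_*,k)\big(\im(\la_3/\pa_\si\la_1)+o(1)\big).
\]
This proves b). By \eqref{flux}, at $(U_*,k_*,0)$ we have
\[
\mu^3\,\Gamma\cdot U_*=\sqrt2\,j\cos(3\pi/4-2b)+O(\de^{1/2}).
\]
This is positive, since $1<b<\pi/2$. Shrinking $a_0$ and $\cN$, we obtain c). All the
smallness conditions on $\mu$ are absolute, and they determine $R_0$.\qed

\section{Proof of Theorem \ref{main}}
Let $\PP$ be the projection onto divergence free fields of mean zero on $\T^2$. With
the notation of Theorem \ref{rolls}, put $r_+=\max(r,0)$ and
\[
\mathcal G(U,k)=r_+\,\Gamma(U,k,r_+).
\]
We first place modulated rolls on a portion $D$ of the lower wall.

\begin{proposition}\label{trans}
Let $I$ be a compact interval. Let $U$ be smooth on $I\times\T^2$, divergence free and
of mean zero. Let $D\subset\T^2$ be an open disc, or the empty set. Let $\theta$ be
smooth on $I\times\overline D$, and assume that
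\begin{equation}\label{hj}
(U,\nabla\theta)\in\cN,\qquad\pa_t\theta+\omega(U,\nabla\theta)=0,\qquad
r(U,\nabla\theta)<0\ \text{ on }I\times\pa D .
\end{equation}
Then the equations \eqref{ns}, \eqref{bc} have smooth solutions on $I$, with smooth
forces $f^\nu$, such that $u^\nu-U$ and
\[
f^\nu-\PP\big(\pa_tU+(U\cdot\nabla)U+2U+\mathbf 1_D\,\mathcal G(U,\nabla\theta)\big)
\]
are $O(\nu^{1/4})$ in $C(I;L^2(\Om))$.
\end{proposition}

\begin{proof}
Let $\eta$ be smooth, with $\eta=0$ on $(-\infty,1]$, $\eta=1$ on $[2,\infty)$ and
$0\le\eta\le1$. Put $k=\nabla\theta$, and set $a=\eta(r/\sqrt\nu)\sqrt{r_+}$ in $D$ and
$a=0$ elsewhere. Then $a$ is smooth, and
\begin{equation}\label{amp}
|a(a^2-r)|\le C\nu^{3/4},\quad|a^2-r_+|\le C\nu^{1/2},\quad
|\pa_{t,x}^pa|\le C\nu^{1/4-p/2}\ \ (p\ge1).
\end{equation}
We evaluate the profiles of Theorem \ref{rolls} at these parameters, at
$\vt=\theta/\nu$, and at $z=z_0=x_3/\nu$. Put also $z_1=(1-x_3)/\nu$.

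Let $\chi$ be a cut-off, equal to one on $[0,\frac14]$ and supported in $[0,\frac12]$.
Let $\beta\in C_c^\infty([0,\infty))$ satisfy $\beta(0)=1$ and $\int\beta=0$. Let
$\tilde w$ be the primitive of $w$ in $\vt$ with mean zero. Define
\begin{gather*}
\mathcal M=\chi(x_3)(E_U-U+m)(z_0)+\chi(1-x_3)(E_U-U)(z_1),\\
Q=\frac1\nu\int_0^1\mathcal M\,dx_3,
\end{gather*}
and let $Q^0$ be $Q$ minus its mean over $\T^2$. Set
\begin{align*}
u_h^\nu&=U+\mathcal M-\nu\big(1-\beta(z_0)-\beta(z_1)\big)Q^0
+\nu\,\pa_3(\chi\psi\hat k)+\nu\,i\nabla_h(\chi\tilde w/|k|),\\
u_3^\nu&=-\int_0^{x_3}\dv_hu_h^\nu .
\end{align*}
The field $u_h^\nu$ vanishes on both walls, and $\int_0^1u_h^\nu\,dx_3$ is divergence
free. So $\dv u^\nu=0$, and \eqref{bc} holds.

We say that a field is a layer of size $A$ if its derivatives of order $p\le2$ are
$O\big(A\nu^{-p}(e^{-cz_0}+e^{-cz_1})\big)$. By \eqref{amp},
\[
u^\nu=U+\nu u^B+L+L' .
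\]
Here $L=(\cU-U)(z_0)+(E_U-U)(z_1)$ is a layer of size one, and $L'$ is a layer of size
$\nu^{3/4}$. The horizontal part of $u^B$ is $-Q^0$, and its vertical part is affine in
$x_3$. Its derivatives of order $p$ are $O(\nu^{-1/4-p/2})$.

Insert this into \eqref{ns}, with the pressure $\mathcal P$. Consider first the terms
which contain a layer. Their leading parts, of order $\nu^{-1}$, are obtained by
differentiating $L$ and $\mathcal P$ only in $\vt$, $z_0$, $z_1$. By \eqref{hj} they
reproduce \eqref{layer}, and leave $\nu^{-1}a(a^2-r)\mathcal E$. This remainder, and
all the other terms containing a layer, are
$O\big(\nu^{-1/4}(e^{-cz_0}+e^{-cz_1})\big)$. So they are $O(\nu^{1/4})$ in $L^2$.

The terms without a layer add up to
\[
\pa_tU+(U\cdot\nabla)U+\tfrac2\nu\,iU-2iQ^0+O(\nu^{1/4}).
\]
By Theorem \ref{rolls} c), $-2iQ=2(1+i)U+\mathbf 1_D\mathcal G+O(\nu^{1/2})$. Since
$iU$ is a gradient, the assertion follows after gradients are absorbed in the pressure.
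\end{proof}

We also need the following observation. Fix $\nu$. Let $u'$ and $u''$ be smooth
divergence free fields satisfying \eqref{bc}, defined before and after a time $t'$
respectively. Extend $u'$ smoothly, and pass from $u'$ to $u''$ by a monotone cut-off
in time on $[t',t'+\tau]$. The result is a smooth solution. Its force differs from the
original one, in $L^1_tL^2_x$, by at most
\begin{equation}\label{glue}
\|u'(t')-u''(t')\|_{L^2}+o(1)\qquad\text{as }\tau\to0 .
\end{equation}

\emph{Proof of Theorem \ref{main}. Step 1. The additional friction.} At each time
$\bar u$ vanishes somewhere, since its stream function has a maximum. So there is
$(t_0,x_0)$, with $0<t_0<T$, such that $U_*=\bar u(t_0,x_0)$ has length $R_0$. Choose
$k_\pm$ close to $k_*$ with $\pm r(U_*,k_\pm)>0$. Let $D$ be a small disc with center
$x_0$ and radius $d$, and put
\[
\theta_0(x)=\Big(k_-+(k_+-k_-)\,\chi(|x-x_0|/d)\Big)\cdot(x-x_0).
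\]
Then $\nabla\theta_0$ is close to $k_*$, uniformly in $d$. It equals $k_+$ near $x_0$
and $k_-$ near $\pa D$. Choose $\varepsilon>0$ so that, for $|U-U_*|\le2\varepsilon$,
the points $(U,\nabla\theta_0)$ stay in a compact subset of $\cN$, and
$\pm r(U,k_\pm)>0$. Then choose $d$ so that $|\bar u(t_0)-U_*|\le\varepsilon$ on
$\overline D$.

For $|U-U_*|\le2\varepsilon$ set
$g(x,U)=\mathbf 1_D\,\mathcal G(U,\nabla\theta_0(x))$. Extend $g$ to all $U$ by
projection onto this ball. It is bounded and Lipschitz. For every continuous $U$, the
field $g(\cdot,U)$ has compact support in $D$ and $\int g\cdot U_*>0$. A curl free
field with compact support in a disc has integral zero. Hence
\begin{equation}\label{nonzero}
\PP g(\cdot,U)\ne0 .
\end{equation}

\emph{Step 2. The limit flow.} Let $t_1\in(t_0,T)$. We construct a solution of
\begin{equation}\label{mod}
\pa_t\tilde u+\PP(\tilde u\cdot\nabla)\tilde u+2\tilde u
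+\mathbf 1_{(t_0,t_1)}\,\PP g(\cdot,\tilde u)=f
\end{equation}
which equals $\bar u$ on $[0,t_0]$. Divide $[t_0,t_1]$ into $N$ equal intervals. On an
interval with left end $t'$, replace $g(\cdot,\tilde u)$ by the mollification at scale
$1/N$ of $g(\cdot,U_N(t'))$. We then have two-dimensional Euler equations with linear
friction and a smooth force. For smooth data these have global smooth solutions. This
defines $U_N$ on $[0,T]$, step by step.

We have $\|\curl g(\cdot,U)\|_{L^4}\le C(1+\|\curl U\|_{L^4})$. So the vorticity
equation and Gronwall's lemma bound $U_N$ in $L^\infty_tW^{1,4}_x$, and $\pa_tU_N$ in
$L^\infty_tL^4_x$. The bounds are independent of $N$ and $t_1$. Thus the $U_N$ are
equicontinuous, and a subsequence converges uniformly to a solution $\tilde u$ of
\eqref{mod}. If $t_1-t_0$ is small, then $|U_N-U_*|<2\varepsilon$ on
$[t_0,t_1]\times\overline D$.

By \eqref{nonzero}, there is a smooth $\xi=\PP\xi$ with
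$\int g(\cdot,\bar u(t_0))\cdot\xi>0$. If $t_1-t_0$ is small, equicontinuity shows that
$\int(\tilde u-\bar u)\cdot\xi$ is strictly decreasing on $[t_0,t_1]$. So
$\tilde u(t_1)\neq\bar u(t_1)$. After $t_1$ both fields solve \eqref{eu}, and
\[
\Big|\frac d{dt}\|\tilde u-\bar u\|_{L^2}^2\Big|\le C\|\tilde u-\bar u\|_{L^2}^2 .
\]
Hence $\tilde u(T)\ne\bar u(T)$. By \eqref{nonzero} and \eqref{mod}, different values
of $t_1$ give different fields $\tilde u$.

\vspace{.2cm}
\emph{Step 3. The viscous flows.} Fix $N$, and subdivide the intervals of Step 2
further. On each piece solve $\pa_t\theta+\omega(U_N,\nabla\theta)=0$ by
characteristics, starting from $\theta_0$ at the left end. If the pieces are short
enough, $\theta$ is smooth, satisfies \eqref{hj}, and
$|\nabla\theta-\nabla\theta_0|\le1/N$. Apply Proposition \ref{trans} to $U_N$ on each
piece. Apply it with $D=\emptyset$ on $[0,t_0]$ and $[t_1,T]$.

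The number of pieces does not depend on $\nu$. At each junction both solutions converge
to $U_N$ in $L^2$, and at $t=0$ the given data $u_0^\nu$ do so too. By \eqref{glue} we
may join the data and all the pieces with an additional force which tends to zero in
$L^1_tL^2_x$. We obtain smooth solutions $u^\nu_N$ on $[0,T]$ with data $u_0^\nu$.
They converge to $U_N$ in $C([0,T];L^2)$, and their forces satisfy
\[
\limsup_{\nu\to0}\|f_N^\nu-f\|_{L^1_tL^2_x}\le\varepsilon_N .
\]
Here $\varepsilon_N$ bounds the difference between
$\mathbf 1_D\mathcal G(U_N,\nabla\theta)$ and the mollified, frozen friction of Step 2.
It tends to zero, because $\mathcal G$ is Lipschitz and the $U_N$ are equicontinuous.
It remains to let $N=N(\nu)$ tend to infinity sufficiently slowly, along the
subsequence of Step 2.\qed

\section{Proof of Theorem \ref{unforced}}
We construct a solution up to an error $O(e^{-c/\nu})$. For a short time such an error
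can be removed without any stability information.

Let $U_*=U_0e_1$. Choose $k_+$ close to $k_*$ with $r(U_*,k_+)>0$, and
$k=k^\nu\in\nu\mathbb Z^2$ with $k^\nu\to k_+$. Constants may now depend on $U_0$ and
$k_+$, but not on $\nu$.

Add to \eqref{sys} a small source $S$ in the weighted data space of Section 4, Step 2.
The reduction made there still applies. At $S=0$ and $a=r(U_*,k_+)^{1/2}$, the
derivatives of $\la$ with respect to $\si$ and $a$ are $a\,\pa_\si\Lambda$ and
$2a^2\pa_r\Lambda$. By Section 4, Step 6, they are linearly independent over $\R$. So
we may solve $\la=0$ for $(\si,a)$. This gives an exact solution of the layer equations
with source $S$. We describe it by its frequency $\omega(U,k,S)$ and its deviation from
$U$,
\[
Z=(\psi,w,E_U-U+m)=\mathcal Z(U,k,S).
\]
Both are analytic near $(U_*,k_+,0)$.

Define the bounded linear functional
$\mathcal LZ=-4\int_0^\infty(E_U-U+m)\cdot e_2\,dz$. We look for a profile $Z=Z(s)$
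below a uniform stream
\begin{equation}\label{bulk}
U=s\,e_1+\tfrac\nu2(\mathcal LZ)\,e_2,\qquad\dot s=\mathcal LZ,
\end{equation}
with phase $\vt=\nu^{-1}\big(k\cdot x_h-\int_0^t\omega\big)$. At the upper wall we use
the mirror image of the same profile.

By \eqref{bulk}, $\dot U+\frac2\nu iU$ is parallel to $e_2$, so it is balanced by the
pressure $\pi(t)x_2$. The fluxes of the stream and of the two layers in the direction
$e_2$ cancel. The time dependence of $s$ adds to the layer equations the source
$\nu(\mathcal LZ)\,\mathcal BZ'(s)$. Here $\mathcal B$ is a bounded linear operator
into the data space. Up to constant factors, it applies $\Delta$ to the first component
and leaves the others unchanged. We therefore have to solve
\begin{equation}\label{fix}
Z=\mathcal Z\Big(s\,e_1+\tfrac\nu2(\mathcal LZ)e_2,\ k,\
\nu(\mathcal LZ)\,\mathcal BZ'\Big).
\end{equation}

Complexify the spaces. Choose $d>0$ so small that $Z_0(s)=\mathcal Z(se_1,k,0)$ is
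holomorphic and bounded for $|s-U_0|<3d$. Define $Z_{p+1}$ by inserting $Z_p$ in the
right hand side of \eqref{fix}. Let $\varepsilon_p$ be the supremum of
$\|Z_p-Z_{p-1}\|$ on the disc $|s-U_0|\le2d-pA\nu$, where $A$ is a large constant. Then
$\varepsilon_1\le C\nu$.

Suppose that $\varepsilon_l\le2^{1-l}\varepsilon_1$ for $l\le p$. On the next disc,
Cauchy's estimate gives $\nu\|Z_p'-Z_{p-1}'\|\le\varepsilon_p/A$ and $\|Z_p'\|\le C$.
So $Z_{p+1}$ is defined, and
\[
\varepsilon_{p+1}\le C(A^{-1}+\nu)\,\varepsilon_p\le\varepsilon_p/2 .
\]
We stop at $p=\lfloor d/(A\nu)\rfloor-1$. For real $s$ with $|s-U_0|\le d$, the
function $Z=Z_p$ is real and equals $Z_0+O(\nu)$. It satisfies \eqref{fix} up to
$O(e^{-c/\nu})$.

Let $s^\nu$ solve \eqref{bulk} with $s^\nu(0)=U_0$. Cut off the profiles by $\chi(x_3)$
and $\chi(1-x_3)$, and add them to $U$. An exponentially small horizontal field
depending on $(t,x_3)$ restores \eqref{bc} and \eqref{chan} exactly. By elliptic
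regularity the iteration can be carried out in Sobolev spaces of any fixed order, and
each iterate is smooth. So, on a time interval independent of $\nu$, we obtain a smooth
divergence free field $u^{app}$. It is bounded, satisfies
$|\nabla u^{app}|\le C/\nu$, and solves \eqref{ns} with a force which is
$O(e^{-c/\nu})$ in $L^2$.

Take $u_0^\nu=u^{app}(0)$, and let $u^\nu$ be any Leray--Hopf solution with $f^\nu=0$.
The Coriolis force does no work. By \eqref{chan}, neither does the pressure. The energy
inequality for the difference gives
\[
\|u^\nu(t)-u^{app}(t)\|_{L^2}\le Ce^{(Ct-c)/\nu}.
\]
This tends to zero uniformly on $[0,t_1]$ if $t_1<c/C$. Moreover
$\|u^{app}-s^\nu e_1\|_{L^2}\le C\sqrt\nu$. By Theorem \ref{rolls} c), $s^\nu$
converges to the solution of
\[
\dot s=-2s-2\,\mathcal G(se_1,k_+)\cdot e_1,\qquad s(0)=U_0 .
\]
Since $\mathcal G(se_1,k_+)\cdot e_1>0$ for $s$ near $U_0$, we have
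$s(t)<U_0e^{-2t}$ on $(0,t_1]$, after decreasing $t_1$ if necessary.\qed

\end{document}
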